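\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Fluctuations beyond the bulk]{Determinantal point processes on polarized complex manifolds: fluctuations beyond the bulk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the determinantal point process defined by the holomorphic sections of a high power $kL$ of an ample line bundle, for a $C^{1,1}$ metric whose curvature may change sign. Berman's central limit theorem concerns test functions supported in the bulk of the droplet. We prove a central limit theorem for all Lipschitz test functions, in every dimension, when the Monge--Amp\`ere foliation outside the droplet consists almost everywhere of discs. No symmetry is assumed, and the boundary part of the variance is an integral of Dirichlet norms along the leaves. For random normal matrices we obtain the theorem whenever the droplet is the closure of a connected open set and the Laplacian of the potential is bounded below on it by a positive constant, however irregular the boundary may be. The main tool is an exact identity comparing two Bergman kernels. It also proves the second moment bound conjectured by Berman, with a constant independent of the weight and the measure.
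\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A finite-dimensional Hilbert space of functions determines a random configuration of points, whose density is the squared modulus of a Slater determinant. Weighted polynomials in one complex variable give the eigenvalues of random normal matrices, or equivalently a planar Coulomb gas. Holomorphic sections of a line bundle give a gas of free fermions in a magnetic field on a complex manifold, studied by Berman in \cite{Be18}. As the number of particles grows, they fill out a compact droplet determined by pluripotential theory.

Inside the droplet the fluctuations are local and are described by a Gaussian free field. At its boundary the correlations have long range. In the plane they are transmitted through the complement of the droplet by harmonic extension. It was proposed in \cite[Section 7]{Be18} that in higher dimensions they are transmitted along the leaves of the Monge--Amp\`ere foliation, and the proof of a corresponding central limit theorem (CLT) was left as an open problem. The present paper solves this problem when the leaves are discs. Some restriction on the leaves is needed (Section \ref{sec:outlook}).

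\subsection{Statement of the main results}

Let $L$ be an ample line bundle on a compact connected complex manifold $X$ of dimension $n$. Fix a $C^{1,1}$ weight $\phi$ on $L$, that is, a metric written locally as $e^{-\phi}$, and a continuous positive volume form $\mu$. Let $s_1,\dots,s_{N_k}$ be an orthonormal basis of $H^0(X,kL)$ for the norm defined by $(k\phi,\mu)$. We equip $X^{N_k}$ with the probability measure $|\det(s_i(x_j))|^2\mu^{\otimes N_k}/N_k!$ and set
\[
\cN_k[u]=\sum_j u(x_j),\qquad \widetilde\cN_k[u]=\cN_k[u]-\EE\,\cN_k[u].
\]
Let $\psi$ be the equilibrium weight, the supremum of all plurisubharmonic (psh) weights below $\phi$. It is of class $C^{1,1}$. Put
\[
D=\{\psi=\phi\},\qquad T=(dd^c\psi)^{n-1}/(n-1)!.
\]
We call $D$ the \emph{droplet}. The \emph{weak bulk} $S$ consists of the points of $D$ at which $\phi$ and $\psi$ have a common second order Taylor expansion and $dd^c\phi>0$. The \emph{bulk} $B$ consists of the interior points of $D$ near which $dd^c\phi$ dominates a K\"ahler form. It is contained in $S$ up to a null set. For a real Lipschitz function $u$ define
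\begin{equation}\label{eq:sigma}
\sigma^2(u)=\inf\Big\{\int_X dv\wedge d^cv\wedge T:\ v\text{ Lipschitz},\ v=u\text{ on }D\Big\}.
\end{equation}
We say that \emph{the CLT holds for $u$} if
\begin{equation}\label{eq:clt}
\lim_{k\to\infty}\EE\exp\big(tk^{-(n-1)/2}\widetilde\cN_k[u]\big)=\exp\big(t^2\sigma^2(u)/2\big)
\end{equation}
locally uniformly in $t\in\C$. Then $k^{-(n-1)/2}\widetilde\cN_k[u]$ converges, in distribution and with all moments, to a centered normal variable of variance $\sigma^2(u)$.

\subsubsection{Fluctuations up to the boundary}

Write $\Delta_r=\{|\zeta|<r\}\subset\C$ and $\Delta=\Delta_1$.

\begin{defn}\label{def:tube}
Let $r>1$ and let $W$ be a ball in $\R^{2n-2}$ (a point if $n=1$). A \emph{tube} is a $C^2$ diffeomorphism $\Phi$ from $\Delta_r\times W$ onto an open subset of $X$ such that
\begin{enumerate}
\item[(T1)] each $\Phi(\cdot,\alpha)$ is holomorphic on $\Delta$, and $\Phi^{-1}(D)=\{|\zeta|\ge1\}$;
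\item[(T2)] on $\Delta\times W$, the form $\Phi^*dd^c\psi$ is the pull-back of a continuous nondegenerate two-form $\beta$ on $W$;
\item[(T3)] $dd^c\phi$ dominates a fixed K\"ahler form almost everywhere on $\Phi(\{|\zeta|\ge1\})$.
\end{enumerate}
The discs $\Phi(\Delta,\alpha)$ are called \emph{leaves}. The weight $\phi$ is \emph{of disc type} if $T=0$ almost everywhere outside the union of $B$ and the images of all tubes.
\end{defn}

Nothing is required on the exceptional set, so leaves may degenerate and $\partial D$ may be singular there. The forms $\beta$ define a measure $\beta_{n-1}=|\beta^{n-1}|/(n-1)!$ on the set $\cM$ of all leaves. For a leaf $\ell=\Phi(\Delta,\alpha)$, let $\hat u_j(\ell)$ be the Fourier coefficients of $u(\Phi(e^{i\theta},\alpha))$. Our main result is the following.

\begin{thm}\label{thm:main}
If $\phi$ is of disc type, then the CLT holds for every real Lipschitz function $u$ on $X$, and
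\begin{equation}\label{eq:formula}
\sigma^2(u)=\int_B du\wedge d^cu\wedge T+\frac12\int_{\cM}\sum_{j\in\mathbb Z}|j|\,|\hat u_j(\ell)|^2\,\beta_{n-1}.
\end{equation}
\end{thm}

The theorem applies, for example, to sections vanishing to a small order along a smooth hypersurface, for an arbitrary smooth positively curved metric. It also applies to polynomials in $\C^n$ with weights such as $\sum|z_j|^{2p_j}$, $p_j\ge1$, whose curvature may degenerate at points of $\partial D$. See Section \ref{sec:ex}.

\subsubsection{Irregular droplets}

The next result does not involve a foliation. A Lipschitz function $g$, or a Lipschitz section $g$ of a Hermitian holomorphic line bundle, is called \emph{admissible} if
\begin{equation}\label{eq:adm}
\tfrac{i}{2\pi}\,\overline{\db g}\wedge\db g\le C\,dd^c\psi\quad\text{almost everywhere}
\end{equation}
for some constant $C$. Let $\cR$ be the space of real parts of admissible functions. It contains every real Lipschitz function with compact support in $B$.

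\begin{thm}\label{thm:rough}
Let $\phi$ be any $C^{1,1}$ weight.
\begin{enumerate}
\item The CLT holds for every $u\in\cR$, with $\sigma^2(u)=\int_Xdu\wedge d^cu\wedge T$.
\item The CLT holds for every $u\in C^2(X)$ which is a uniform limit on $D$ of elements of $\cR$.
\item If $\cR$ is dense in $C^0(D)$ and $T=0$ almost everywhere on $D\setminus S$, then the CLT holds for every real Lipschitz function.
\end{enumerate}
\end{thm}

For ample $L$, the first item contains the CLT of \cite[Theorem 1.5]{Be18}. The third has the following consequence.

\begin{cor}\label{cor:plane}
Let $\phi\in C^{1,1}_{loc}(\C)$ satisfy $\phi\ge(1+\eps)\log|z|^2$ near infinity for some $\eps>0$, and consider the eigenvalues of the associated random normal matrices. Suppose that the Laplacian of $\phi$ is bounded below by a positive constant almost everywhere on $D$, and that the interior of $D$ is connected and dense in $D$. Then the CLT holds for every bounded real Lipschitz function $u$, with
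\[
\sigma^2(u)=\frac1{4\pi}\int_\C|\nabla u^D|^2\,dx\,dy .
\]
Here $u^D$ equals $u$ on $D$ and is its bounded harmonic extension outside $D$.
\end{cor}

In particular, $\partial D$ may have cusps, and it may touch itself.

\subsubsection{The second moment of the Bergman kernel}

Let $A$ be a very ample line bundle, with sections $t_0,\dots,t_M$ embedding $X$ in $\PP^M$. Give $A$ the metric for which $\sum|t_j|^2=1$, and denote its curvature form by $\omega_A$. The chordal distance $\delta$, defined by
\[
\delta(x,y)^2=1-\Big|\sum t_j(x)\overline{t_j(y)}\Big|^2,
\]
is comparable to any Riemannian distance on $X$. Let $K_k$ be the Bergman kernel of $H^0(X,kL)$.

\begin{thm}\label{thm:moment}
Let $L$ be any holomorphic line bundle on a projective manifold $X$, let $\phi$ be any continuous weight, and let $\mu$ be any finite measure not supported in a proper analytic subset. Then
\[
\iint\delta(x,y)^2|K_k(x,y)|^2\,d\mu(x)\,d\mu(y)\le \dim H^0(X,kL+A)-\dim H^0(X,kL)\le Ck^{n-1},
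\]
where $C$ depends only on $(X,L,A)$. If $u$ is real and $1$-Lipschitz for $\delta$, then
\[
\EE\, e^{t\widetilde\cN_k[u]}\le e^{Ct^2k^{n-1}/4}\qquad\text{for all }t\in\R.
\]
\end{thm}

This proves the conjecture stated at the end of \cite{Be18}, which concerns $C^{1,1}$ weights and continuous volume forms. If $L$ is big and $X$ is not projective, one applies the theorem on a projective modification of $X$.

\subsection{Relation to previous results}

In the plane, the boundary term was obtained by Rider and Vir\'ag \cite{RV} for the Ginibre ensemble and $C^1$ test functions. Ameur, Hedenmalm and Makarov \cite{AHM} treated real-analytic weights and connected droplets with smooth boundary. Lebl\'e and Serfaty \cite{LS} allowed finite smoothness and any temperature, still with a regular boundary and test functions having several derivatives. These papers also compute the correction to the mean, which we do not consider. Deleporte and Lambert \cite{DL} proved a CLT with a boundary term for spectral projectors of Berezin--Toeplitz operators in the plane. Local limits at cusps and double points are studied in \cite{AKMW}, but we know of no earlier CLT for test functions that do not vanish near such points.

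In higher dimensions the closest result is due to Ioos \cite{Io}. He obtains a variance of the form \eqref{eq:formula}, for smooth test functions, when a smooth K\"ahler metric is invariant under a holomorphic circle action which is free on the boundary of the droplet. His manifolds may be noncompact, and his proof uses full expansions of equivariant Bergman kernels. Molag \cite{Mo} finds local edge limits for radial and for product weights. Theorem \ref{thm:main} requires no symmetry, and its proof uses no asymptotics of the kernel at the edge.

Several ingredients are borrowed. From Berman \cite{Be09,Be18} we take the bulk scaling limit, the use of $\psi$ in H\"ormander's estimate, the passage from variances to Laplace transforms, and the principle of turning local inequalities into equalities by a dimension count. Writing a test function in terms of functions holomorphic outside the droplet is an idea of \cite{AHM}. For measures on real algebraic varieties, the bound in Theorem \ref{thm:moment} is due to Berman and Ortega-Cerd\`a \cite{BO}, whose proof also rests on comparing dimensions.

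The new ingredient is the identity in Proposition \ref{prop:id}. It shows that covariances are controlled by the \emph{positive} measure obtained by subtracting the one-point function of $kL$ from that of $kL+A$. The total mass of this measure is known by Riemann--Roch. We show that the bulk and the boundaries of the leaves already account for all of it, so that the exceptional set contributes nothing.

\subsection*{Organization}
Section \ref{sec:ex} contains examples and the proof of Corollary \ref{cor:plane}. Section \ref{sec:eq} concerns the equilibrium weight and its foliation. The estimates for Bergman kernels, including Theorem \ref{thm:moment}, are in Section \ref{sec:berg}. In Section \ref{sec:hank} we combine them with $L^2$-estimates for $\db$. Theorems \ref{thm:main} and \ref{thm:rough} are proved in Section \ref{sec:lin}, and Section \ref{sec:outlook} discusses the role of the hypotheses.

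\subsection{Notation and general setup}

We use $dd^c=\frac i{2\pi}\partial\db$. Pointwise norms of sections always include the metric. Let $\Pi_k$ be the Bergman projection and $\rho_k(x)=|K_k(x,x)|$ the one-point function. After choosing a unit vector in the fiber over $x$, we write $K_x$ for the section reproducing the value at $x$. Thus $K_x(x)=\|K_x\|^2=\rho_k(x)$. A prime denotes the corresponding object for $kL+A$. When $L$ is ample we take $A=aL$ for some integer $a$.

For bounded complex functions $f,g$ let
\[
Q_k(f,g)=k^{1-n}\,\EE\big(\widetilde\cN_k[f]\,\overline{\widetilde\cN_k[g]}\big),\qquad Q_k(f)=Q_k(f,f).
\]
The determinantal structure gives the standard formulas
\begin{equation}\label{eq:var}
Q_k(f)=\iint|f(x)-f(y)|^2d\nu_k=k^{1-n}\|(1-\Pi_k)f\Pi_k\|^2_{HS},
\end{equation}
where $\nu_k=\frac12k^{1-n}|K_k|^2\mu\otimes\mu$ and $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm. For real $u$ and $t$ we also have
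\begin{equation}\label{eq:tilt}
\frac{d^2}{dt^2}\log\EE\, e^{t\widetilde\cN_k[u]}=\Var_{e^{tu}\mu}\cN_k[u],
\end{equation}
the variance being taken for the process in which $\mu$ is replaced by $e^{tu}\mu$.

\section{Examples}\label{sec:ex}

\subsection{Weights with poles}\label{sub:poles}

Let $Y\subset X$ be a hypersurface and $\phi_0$ a smooth weight on $L$. Let $\phi_*$ be a weight, locally $C^{1,1}$ on $X\setminus Y$, such that $\phi_*-\phi_0\to+\infty$ at $Y$. Let $\mu_*$ be a continuous positive volume form on $X\setminus Y$ which integrates $e^{-k(\phi_*-\phi_0)}$ for large $k$. The main example is $\C^n\subset\PP^n$, with Lebesgue measure and $\phi_*\ge(1+\eps)\log|z|^2$ near infinity. Theorems \ref{thm:main} and \ref{thm:rough} extend to this setting, for bounded measurable test functions which agree near $D$ with a function covered by the theorem in question.

To see this, let $\psi$ be the envelope of $\phi_*$ and take $C>\sup(\psi-\phi_0)$. Choose a smooth nondecreasing function $\Theta$ with $\Theta(t)\le t$, with $\Theta(t)=t$ for $t\le C$, and constant for large $t$. Then $\phi=\phi_0+\Theta(\phi_*-\phi_0)$ is a $C^{1,1}$ weight on $X$ with the same envelope and the same droplet. Choose a continuous positive volume form $\mu$ on $X$ so that $(\phi,\mu)=(\phi_*,\mu_*)$ on a neighborhood $U$ of $D$.

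By \eqref{eq:dom} and \eqref{eq:mean} below,
\[
\sup_X|s|^2e^{k(\phi-\psi)}\le Ck^n\int_U|s|^2d\mu .
\]
Hence, for both processes, the probability of finding a point outside $U$ is $O(e^{-ck})$. Conditioned on the complementary event, the two processes have the same law. So the variances of bounded linear statistics differ by an exponentially small amount. This remains true, uniformly, when the measures are multiplied by uniformly bounded positive densities with uniformly bounded inverses which agree on $U$. By \eqref{eq:tilt}, the limits \eqref{eq:clt} are the same.

\subsection{Random normal matrices (proof of Corollary \ref{cor:plane})}

Here $X=\PP^1$, the bulk $B$ is the interior of $D$, and $D\setminus S$ is a null set. We check the density hypothesis of Theorem \ref{thm:rough}(3).

Move a point of $B$ to infinity. Then $\PP^1\setminus B$ is a compact subset of $\C$ with connected complement, and its boundary is $D\setminus B$. The Walsh--Lebesgue theorem \cite[Chapter II]{Ga} states that every real continuous function on the boundary of such a set is a uniform limit of real parts of polynomials. Given a smooth real $v$ and $\eps>0$, choose a polynomial $p$ with $|v-\re p|<\eps$ on $D\setminus B$. Take $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$, equal to $1$ near infinity and at all points of $D$ where $|v-\re p|\ge\eps$. The function $f=\chi v+(1-\chi)p$ is admissible, because $\db f$ has compact support in $B$. Moreover $|v-\re f|<\eps$ on $D$. The formula for $\sigma^2(u)$ is Dirichlet's principle. \qed

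\subsection{Multivariate orthogonal polynomials}

Let $\phi\in C^{1,1}_{loc}(\C^n)$ be psh, with the growth in Section \ref{sub:poles}, and suppose that $\phi(e^{i\theta}z)=\phi(z)$. Assume that $\phi$ is $C^3$ and strictly psh outside a closed null set $Z$ which is a union of complex lines through $0$, together with $0$. We claim that $\phi$ is of disc type. First,
\[
\psi(z)=\inf_{t\ge0}\big(\phi(e^{-t/2}z)+t\big).
\]
Indeed, the right side is psh by Kiselman's minimum principle \cite{Ki}, it has logarithmic growth, and it dominates every competitor by the maximum principle on lines. Hence $D=\{m\le1\}$, where $m=\sum z_j\partial\phi/\partial z_j$.

Outside $Z$, the set $\{m=1\}$ is a $C^2$ circle bundle over an open subset of $\PP^{n-1}$. If $z(\alpha)$ is a local section, then $\Phi(\zeta,\alpha)=z(\alpha)/\zeta\in\PP^n$ satisfies (T1) and (T3), after shrinking the domain. For $0<|\zeta|\le1$ we have $\psi\circ\Phi=\phi(z(\alpha))-\log|\zeta|^2$, so $dd^c\psi$ descends to a form $\beta$ on $\PP^{n-1}$. Since $d^c\psi=d^c\phi$ along $\{m=1\}$, the pull-back of $\beta$ to this hypersurface is the restriction of $dd^c\phi$, which has rank $2n-2$. This gives (T2). The bulk and these tubes cover $\PP^n$ up to a null set, as claimed.

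\subsection{Sections vanishing along a hypersurface}

Let $\phi$ be smooth with positive curvature, let $Y=\{s_Y=0\}$ be a smooth hypersurface, and let $\lambda>0$ be small and rational. The sections of $kL$ vanishing to order $k\lambda\in\mathbb Z$ along $Y$ fit into Section \ref{sub:poles}. The ample bundle is a multiple of $L-\lambda Y$, and the weight is the same multiple of $\phi-\lambda\log|s_Y|^2$.

Ross and Witt Nystr\"om \cite[Sections 1.1 and 1.5]{RWN} prove the following for small $\lambda$. The boundary $\partial D$ is smooth, and $X\setminus D$ is foliated by a smooth family of holomorphic discs attached to $\partial D$. Outside $D\cup Y$, the form $dd^c\psi$ is smooth, has rank $n-1$ and vanishes on the discs. The boundaries of the discs are the orbits, in a level set of the Hamiltonian, of a smooth circle action which is defined near $Y$, preserves $dd^c\phi$ and is in general not holomorphic.

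These orbits are characteristics of $\partial D$, so the discs are transverse to $\partial D$ and the family extends locally to a diffeomorphism as in (T1). The closed form $dd^c\psi$ descends to the parameter space, which gives (T2), and (T3) is clear. Thus Theorem \ref{thm:main} applies, with no symmetry assumption on $(X,Y,\phi)$.

\section{The equilibrium weight and its foliation}\label{sec:eq}

\subsection{The Dirichlet form}

By \cite{Be09} (see \cite[Theorem 3.1]{Be18}), $\psi$ is $C^{1,1}$, $dd^c\psi=dd^c\phi$ almost everywhere on $D$, and the measure $\mu_e=(dd^c\psi)^n/n!$ is carried by $S$. In particular $T$ is a closed positive form with bounded coefficients. We shall use the domination principle
\begin{equation}\label{eq:dom}
\sup_X|s|^2e^{k(\phi-\psi)}=\sup_D|s|^2,\qquad s\in H^0(X,kL).
\end{equation}
To prove it, suppose that $|s|<1$ on $D$, and let $\chi$ be the psh weight $\phi+k^{-1}\log|s|^2$. Then $\chi<\phi$ near $D$, so $(1-\theta)\psi+\theta\chi\le\phi$ on $X$ for small $\theta>0$. This weight is therefore at most $\psi$, which means that $\chi\le\psi$.

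For Lipschitz functions or sections $f,g$ put
\[
\Gamma(f,g)=\tfrac i{2\pi}\,\overline{\db g}\wedge\db f\wedge T,\qquad \cE(f,g)=\int_X\Gamma(f,g),\qquad \cE_S(f,g)=\int_S\Gamma(f,g).
\]
We write a single argument when $f=g$. For real $u$ we have $\Gamma(u)=du\wedge d^cu\wedge T$. Stokes' theorem gives $\cE(f,u)=-\int f\,dd^cu\wedge T$ for real $u\in C^2$. By approximation, $\cE$ is real and symmetric on real Lipschitz functions. If $f$ is admissible, then $\Gamma(f)\le C\mu_e$, so
\begin{equation}\label{eq:offS}
\Gamma(f,g)=0\quad\text{almost everywhere outside $S$, for all $g$.}
\end{equation}
A Lipschitz function vanishing on $D$ has zero differential almost everywhere on $D$. Hence
\begin{equation}\label{eq:orth}
\cE(h,w)=0\quad\text{if $h\in\cR$ and $w$ is real Lipschitz with $w|_D=0$.}
\end{equation}
In particular $\sigma^2(h)=\cE(h)$ for $h\in\cR$. In general, $\sigma$ is a seminorm dominated by $\cE^{1/2}$.

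If $g$ is a Lipschitz section of $A$, let $g^*$ be the section of $-A$ given by its pointwise adjoint. Then $\db g^*=(\nabla^{1,0}g)^*$ for the Chern connection $\nabla$. Applying Stokes' theorem to $\langle\nabla g,g\rangle\wedge T$, first for smooth $g$, gives the Bochner--Kodaira identity
\begin{equation}\label{eq:BK}
\cE(g^*)-\cE(g)=\int_X|g|^2\,\omega_A\wedge T.
\end{equation}

\subsection{Tubes}

The leaves are connected, closed in $X\setminus D$, and tangent to the kernel of $dd^c\psi$. Therefore a leaf which meets the image of a tube is a leaf of that tube, and distinct leaves have disjoint closures. Let $\Omega$ be the union of all leaves and $\Sigma\subset\partial D$ the union of their boundaries. Both are covered by countably many tubes, and $\Sigma$ is a null set. By (T2), for every bounded two-form $\eta$,
\begin{equation}\label{eq:fub}
\int_\Omega\eta\wedge T=\int_\cM\Big(\int_\ell\eta\Big)\beta_{n-1}.
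\end{equation}
If $\phi$ is of disc type, then $T=0$ almost everywhere outside $B\cup\Omega$.

\begin{lem}\label{lem:tube}
Let $\Phi$ be a tube.
\begin{enumerate}
\item A Lipschitz function or section which has compact support in the image of $\Phi$ and is holomorphic along the leaves is admissible.
\item $\Phi^*A$ has a locally Lipschitz frame $\varepsilon$ which is holomorphic along the leaves, is $C^1$ on each closed leaf, and satisfies $|\varepsilon|=1$ for $|\zeta|\ge1$. On each leaf $\ell$,
\begin{equation}\label{eq:leaf}
\int_\ell\Big(|\varepsilon|^2\omega_A-\tfrac i{2\pi}\nabla^{1,0}\varepsilon\wedge\overline{\nabla^{1,0}\varepsilon}\Big)=\int_\ell\omega_A .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(1) Where $|\zeta|\ge1$, use (T3). By (T2), $dd^c\psi$ extends from $\{|\zeta|<1\}$ to a continuous semipositive form on $\{|\zeta|\le1\}$ whose kernel is exactly the tangent line of the leaf. The bounded form $\db g$ vanishes on this line, so \eqref{eq:adm} holds on compact subsets.

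(2) Take a $C^2$ unit frame $\varepsilon_0$, and write $\nabla_{\partial/\partial\bar\zeta}\,\varepsilon_0=\gamma\varepsilon_0$ with $\gamma\in C^1$. Let $q(\cdot,\alpha)$ be the Cauchy transform of $-\gamma(\cdot,\alpha)1_\Delta$, and put
\[
p(\zeta,\alpha)=q(\zeta,\alpha)-\overline{q(1/\bar\zeta,\alpha)},\qquad|\zeta|\le1 .
\]
Then $\partial p/\partial\bar\zeta=-\gamma$ in $\Delta$ and $\re p=0$ on $\partial\Delta$. By the standard H\"older estimates for the Cauchy transform, $p$ is $C^1$ on each closed disc and locally Lipschitz in $(\zeta,\alpha)$. Extend $p$ to $|\zeta|\ge1$ as a constant along rays, and set $\varepsilon=e^p\varepsilon_0$.

On a leaf, $\theta=-\log|\varepsilon|^2$ satisfies $dd^c\theta=\omega_A$ and vanishes on the boundary. The left side of \eqref{eq:leaf} equals
\[
\int_\ell e^{-\theta}(dd^c\theta-d\theta\wedge d^c\theta)=\int_{\partial\ell}e^{-\theta}d^c\theta=\int_{\partial\ell}d^c\theta=\int_\ell\omega_A.\qedhere
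\]
\end{proof}

For $v\in C^0(D)$, let $\tilde v$ be the function on $D\cup\Omega$ which equals $v$ on $D$ and is the harmonic extension of $v|_{\partial\ell}$ on each leaf $\ell$.

\begin{lem}\label{lem:formula}
If $\phi$ is of disc type, then \eqref{eq:formula} holds for all real Lipschitz $u$. If $u$ is smooth, then also $\sigma^2(u)=-\int\tilde u\,dd^cu\wedge T$.
\end{lem}

\begin{proof}
Let $\mathcal D(u)$ be the right side of \eqref{eq:formula}. Note that $\frac12\sum|j||\hat u_j(\ell)|^2=\int_\ell d\tilde u\wedge d^c\tilde u$. Formula \eqref{eq:fub} and Dirichlet's principle on each leaf give $\mathcal D(u)\le\sigma^2(u)$.

Let $u$ be smooth. Choose functions $\chi_j$ increasing to $1$ on $\Omega\cup\Sigma$, each of the form $\min(1,\sum\chi)$ for a finite sum of nonnegative functions $\chi(\alpha)\in C_c^\infty(W)$ on tubes. Since the tubes are $C^2$, the function $\tilde u$ is locally Lipschitz in each tube. So $u+\chi_j(\tilde u-u)$, extended by $u$ outside $\Omega$, is a competitor in \eqref{eq:sigma}. Its energy is
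\[
\mathcal D(u)+\int_\cM(1-\chi_j)^2\Big(\int_\ell d(u-\tilde u)\wedge d^c(u-\tilde u)\Big)\beta_{n-1},
\]
which tends to $\mathcal D(u)$. Thus $\mathcal D=\sigma^2$ on smooth functions. Both $\mathcal D^{1/2}$ and $\sigma$ are seminorms dominated by the $H^1$ norm, so the equality extends to Lipschitz functions. Finally, for smooth $u$, Green's formula on each leaf gives
\[
-\int\tilde u\,dd^cu\wedge T=\cE(u)+\int_\cM\Big(\int_\ell(u-\tilde u)\,dd^cu\Big)\beta_{n-1}=\mathcal D(u).\qedhere
\]
\end{proof}

\section{Estimates for Bergman kernels}\label{sec:berg}

\subsection{Comparing $kL$ with $kL+A$}

In this subsection we work in the generality of Theorem \ref{thm:moment}. Fix $x\in X$ and unit vectors in the fibers over $x$. Let $b_x=\sum\overline{t_j(x)}\,t_j\in H^0(X,A)$, so that $b_x(x)=1$ and $|b_x|^2=1-\delta(x,\cdot)^2$.

\begin{prop}\label{prop:id}
For every $x\in X$,
\begin{equation}\label{eq:id}
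\rho_k'(x)-\rho_k(x)=\int\delta(x,y)^2|K_k(x,y)|^2d\mu(y)+\|K'_x-b_xK_x\|^2 .
\end{equation}
Moreover, there is a constant $C$, depending only on the embedding, such that for all real $u\in C^2(X)$
\begin{equation}\label{eq:second}
\Big|\int(u(y)-u(x))|K_k(x,y)|^2d\mu(y)\Big|\le C\|u\|_{C^2}\big(\rho_k'(x)-\rho_k(x)\big).
\end{equation}
\end{prop}

\begin{proof}
The section $b_xK_x$ of $kL+A$ is holomorphic, so $\langle b_xK_x,K'_x\rangle=\rho_k(x)$. Hence
\[
\|K'_x-b_xK_x\|^2=\rho'_k(x)-2\rho_k(x)+\int(1-\delta(x,\cdot)^2)|K_x|^2d\mu,
\]
which is \eqref{eq:id}.

Since the $t_j$ define an embedding, there is a linear combination $t$ of them with $t(x)=0$ such that $l(y)=2\re\langle t(y),b_x(y)\rangle$ satisfies $dl=du$ at $x$. By compactness its coefficients can be taken to be $O(\|u\|_{C^1})$, uniformly in $x$. Then
\[
|t|\le C\|u\|_{C^1}\,\delta(x,\cdot),\qquad|u-u(x)-l|\le C\|u\|_{C^2}\,\delta(x,\cdot)^2 .
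\]
The contribution of $u-u(x)-l$ to \eqref{eq:second} is controlled by \eqref{eq:id}. The holomorphic section $tK_x$ vanishes at $x$, so it is orthogonal to $K'_x$. Therefore
\[
\Big|\int l\,|K_x|^2d\mu\Big|=2\big|\re\langle tK_x,\,b_xK_x-K'_x\rangle\big|\le2\|tK_x\|\,\|b_xK_x-K'_x\|.
\]
By \eqref{eq:id}, the first norm is at most $C\|u\|_{C^1}(\rho'_k(x)-\rho_k(x))^{1/2}$ and the second is at most $(\rho'_k(x)-\rho_k(x))^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moment}]
Integrating \eqref{eq:id} gives the first inequality. If $Y$ is a smooth divisor of $A$, restriction to $Y$ bounds the difference of the two dimensions by $\dim H^0(Y,kL+A)=O(k^{n-1})$. By \eqref{eq:var}, $\Var\cN_k[u]\le Ck^{n-1}/2$ for $1$-Lipschitz $u$. This holds for all the measures $e^{tu}\mu$ with the same constant, so it remains to integrate \eqref{eq:tilt} twice.
\end{proof}

\subsection{Asymptotics of the one-point function}

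We return to ample $L$, a $C^{1,1}$ weight and a continuous volume form. The mean value inequality, in frames where $\phi=O(|z|^2)$, gives
\begin{equation}\label{eq:mean}
|s(x)|^2\le Ck^n\int_{\delta(x,\cdot)\le k^{-1/2}}|s|^2d\mu,\qquad s\in H^0(X,kL).
\end{equation}
Together with \eqref{eq:dom}, this yields
\begin{equation}\label{eq:decay}
\rho_k\le Ck^ne^{-k(\phi-\psi)}.
\end{equation}

We also use Berman's bulk universality theorem \cite[Theorem 1.1]{Be18}, in the following form. At $x\in S$ choose coordinates and a holomorphic frame in which $\phi=|z|^2+o(|z|^2)$, and in which $\mu$ has density $c+o(1)$ with respect to Lebesgue measure. Then, locally uniformly,
\begin{equation}\label{eq:scale}
k^{-n}K_k(z/\sqrt k,w/\sqrt k)\to(c\pi^n)^{-1}e^{z\cdot\bar w}.
\end{equation}
The norm on $kL+A=(k+a)L$ is the one defined by $(k+a)\phi$ and another continuous volume form. So \eqref{eq:decay} also holds for $\rho_k'$, and \eqref{eq:scale} holds for $K'_k$ in a frame of $A$ of unit length at $x$.

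\begin{lem}\label{lem:one}
The measures $k^{-n}\rho_ke^{k(\phi-\psi)}\mu$ converge to $\mu_e$ in total variation.
\end{lem}

\begin{proof}
The densities are uniformly bounded by \eqref{eq:decay}. On $S$ they converge pointwise by \eqref{eq:scale}. Since $k^{-n}N_k\to\mu_e(X)=\mu_e(S)$, it follows that $k^{-n}\rho_k\to0$ in $L^1(X\setminus S)$. It remains to show that the densities tend to zero at every $x\notin D$.

Let $s_k$ be a unit vector with $|s_k(x)|^2=\rho_k(x)$, and put $a_k=k^{-n}|s_k|^2e^{k(\phi-\psi)}\le C$. Pass to a subsequence along which $a_k(x)$ tends to its upper limit and $|s_k|^2\mu$ converges weakly. Given $\eps>0$, let $Z$ be the finite set of points of $D$ to which the limit gives mass at least $\eps$. By \eqref{eq:mean}, $\limsup_k\sup_{D\setminus U}a_k\le C\eps$ for every open neighborhood $U$ of $Z$.

Choose $t\in H^0(X,mL)$, for some $m$, vanishing on $Z$ but not at $x$, and such that $\tau=|t|^2e^{m(\phi-\psi)}\le1$. Applying \eqref{eq:dom} to $s_k^pt$ gives $a_k(x)^p\tau(x)\le\sup_Da_k^p\tau$. For fixed $p$, take $U=\{\tau<\eps^p\}$. We obtain $\lim a_k(x)\le C\eps\,\tau(x)^{-1/p}$. Now let $p\to\infty$, and then $\eps\to0$.
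\end{proof}

By Proposition \ref{prop:id}, the measures
\[
\kappa_k=k^{1-n}(\rho'_k-\rho_k)\,\mu
\]
are positive. By Riemann--Roch their masses tend to $\int_X\omega_A\wedge T$. By \eqref{eq:decay} for $\rho_k'$, every weak limit is supported in $D$. For real $v\in C^0$ and $u\in C^2$, polarization of \eqref{eq:var} and the estimate \eqref{eq:second} give
\begin{equation}\label{eq:cov}
Q_k(v,u)=-\int v\,d\tau_k,\qquad|\tau_k|\le C\|u\|_{C^2}\,\kappa_k,
\end{equation}
where $\tau_k$ has density $k^{1-n}\int(u(y)-u(x))|K_k(x,y)|^2d\mu(y)$ with respect to $\mu$.

\section{Weighted $L^2$-estimates and Hankel operators}\label{sec:hank}

Let each of $F_1,F_2$ be either the trivial bundle or $A$, and let $g$ be a Lipschitz section of $F_2-F_1$. In this section $K_x$ refers to $kL+F_1$. For a continuous function $w\ge0$ define
\[
H_k^w(g)=k^{1-n}\int_X\Big(\inf_{s\in H^0(X,kL+F_2)}\int_X|gK_x-s|^2w\,d\mu\Big)d\mu(x).
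\]
This expression is superadditive in $w$. For $w=1$ we denote it by $H_k(g)$. It then equals $k^{1-n}\|(1-\Pi^{F_2}_k)g\Pi_k^{F_1}\|_{HS}^2$, where $\Pi_k^F$ is the Bergman projection for $kL+F$. In particular $H_k(f)=Q_k(f)$ for functions, when $F_1=F_2$ is trivial.

\begin{lem}\label{lem:lower}
For all $g$ and $w$ as above, $\liminf_kH_k^w(g)\ge\int_Sw\,\Gamma(g)$.
\end{lem}

\begin{proof}
Let $x\in S$ be a point where $g$ is differentiable and $w(x)>0$. Use the coordinates of \eqref{eq:scale} and holomorphic frames of unit length at $x$, and write $g=g(0)+\xi\cdot z+\eta\cdot\bar z+o(|z|)$. Restrict the inner integral to $|z|\le R/\sqrt k$, and take the infimum over all holomorphic functions on this ball. This absorbs the term $(g(0)+\xi\cdot z)K_x$.

On the ball $|z|\le R$ with weight $e^{-|z|^2}$, the function $\eta\cdot\bar z$ is orthogonal to all holomorphic functions. After rescaling, \eqref{eq:scale} therefore shows that $k^{1-n}$ times the infimum has lower limit at least
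\[
\frac{w(x)}{c\pi^{2n}}\int_{|z|\le R}|\eta\cdot\bar z|^2e^{-|z|^2}.
\]
As $R\to\infty$ this tends to $w(x)|\eta|^2/(c\pi^n)$, which is the density of $w\,\Gamma(g)$ with respect to $\mu$ at $x$. Fatou's lemma completes the proof.
\end{proof}

\begin{prop}\label{prop:sharp}
If $F_1$ is trivial and $g$ is admissible, then $H_k(g)\to\cE_S(g)=\cE(g)$.
\end{prop}

\begin{proof}
Regard sections of $kL+F_2$ as $(n,0)$-forms with values in $kL+F_2-K_X$. Our $L^2$ norm is then given by the weight $k\phi+\eta$, where $\eta$ is a continuous weight on $F_2-K_X$. Fix $m$ and a smooth strictly psh weight $\chi$ on $mL+F_2-K_X$ with $\chi\le m\psi+\eta$. Put
\[
\Psi_k=(k-m)\psi+\chi,\qquad w=e^{m\psi+\eta-\chi}\ge1,
\]
so that $e^{-\Psi_k}=w\,e^{k(\phi-\psi)}e^{-k\phi-\eta}$.

For $k>m$ the weight $\Psi_k$ is $C^{1,1}$ and strictly psh. By the H\"ormander--Demailly theorem \cite[Theorem 5.1]{De}, any bounded $\db$-closed $(n,1)$-form $\gamma$ with values in this bundle equals $\db v$ for some $v$ with
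\[
\int|v|^2e^{-\Psi_k}\le\int|\gamma|^2_{i\partial\db\Psi_k}e^{-\Psi_k}.
\]
Apply this to $\gamma=K_x\,\db g$, so that $gK_x-v$ is holomorphic. Let $\Lambda(y)$ be the least constant for which \eqref{eq:adm} holds at $y$. The function $\Lambda$ is bounded, and $\Lambda\mu_e=\Gamma(g)$ on $S$. Since $\phi\ge\psi$ and $dd^c\Psi_k\ge(k-m)dd^c\psi$, we get
\[
\int|v|^2w\,d\mu\le\frac1{k-m}\int\Lambda\,|K_x|^2\,w\,e^{k(\phi-\psi)}d\mu .
\]
Integrate over $x$, using $\int|K_x(y)|^2d\mu(x)=\rho_k(y)$. Lemma \ref{lem:one} gives $\limsup H_k^w(g)\le\int_Sw\,\Gamma(g)$.

To remove the factor $w$, use superadditivity and Lemma \ref{lem:lower} for the weight $w-1$:
\[
\limsup H_k(g)\le\limsup H_k^w(g)-\liminf H_k^{w-1}(g)\le\cE_S(g).
\]
The opposite bound is Lemma \ref{lem:lower} for the weight $1$, and $\cE_S(g)=\cE(g)$ by \eqref{eq:offS}.
\end{proof}

\begin{cor}\label{cor:cov}
If $h\in\cR$ and $u$ is real Lipschitz, then $Q_k(h,u)\to\cE(h,u)$.
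\end{cor}

\begin{proof}
Write $h=\re f$ with $f$ admissible. Apply Lemma \ref{lem:lower} to $f+tu$, where $t\in\R$. We have $Q_k(f)\to\cE_S(f)$, and $Q_k(u)$ is bounded by Theorem \ref{thm:moment}. Hence
\[
\liminf_k\,2t\re\big(Q_k(f,u)-\cE_S(f,u)\big)\ge-Ct^2 .
\]
Letting $t\to0$ from both sides gives $\re Q_k(f,u)\to\re\cE_S(f,u)$. The left side is $Q_k(h,u)$. By \eqref{eq:offS}, the right side is $\re\cE(f,u)=\cE(h,u)$.
\end{proof}

The next proposition is the reason why no assumption is needed on the exceptional set.

\begin{prop}\label{prop:mass}
If $\phi$ is of disc type, then every weak limit $\kappa$ of the measures $\kappa_k$ is carried by $B\cup\Sigma$.
\end{prop}

\begin{proof}
Let $g$ be an admissible section of $A$. We have
\begin{align*}
k^{n-1}H_k(g)&=\int|g|^2\rho_k\,d\mu-\|\Pi_k'g\Pi_k\|^2_{HS},\\
k^{n-1}H_k(g^*)&=\int|g|^2\rho'_k\,d\mu-\|\Pi_kg^*\Pi'_k\|^2_{HS}.
\end{align*}
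The two operators on the right are adjoint, so $\int|g|^2d\kappa_k=H_k(g^*)-H_k(g)$. Lemma \ref{lem:lower}, Proposition \ref{prop:sharp} and \eqref{eq:BK} now give
\begin{equation}\label{eq:mass}
\int|g|^2d\kappa\ge\cE_S(g^*)-\cE(g)=\int_X|g|^2\omega_A\wedge T-\int_\Omega\Gamma(g^*).
\end{equation}
Here we used that $T=0$ almost everywhere outside $S\cup\Omega$.

Taking $g$ supported in small balls in $B$ shows that $\kappa\ge\omega_A\wedge T$ on $B$. Next, in a tube, take $g=\chi(\alpha)\xi(|\zeta|)\varepsilon$. Here $\varepsilon$ is the frame of Lemma \ref{lem:tube}, $\chi\in C_c^\infty(W)$ is real, and $\xi$ is a cutoff equal to $1$ on $[0,1]$ and vanishing near $r$. This section is admissible. By \eqref{eq:mass}, \eqref{eq:fub} and \eqref{eq:leaf},
\[
\int_D\chi^2\xi^2\,d\kappa\ge\int_W\chi^2\Big(\int_\ell\omega_A\Big)\beta_{n-1}.
\]
Let $\xi$ decrease to the indicator function of $[0,1]$. Since $\chi$ is arbitrary, the following holds for every Borel set of leaves of the tube: the $\kappa$-mass of the union of their boundaries is at least the $\omega_A\wedge T$-mass of the union of the leaves. Summing over a countable Borel partition of $\cM$ gives $\kappa(\Sigma)\ge\int_\Omega\omega_A\wedge T$. Therefore
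\[
\kappa(B\cup\Sigma)\ge\int_{B\cup\Omega}\omega_A\wedge T=\int_X\omega_A\wedge T=\kappa(X).\qedhere
\]
\end{proof}

\section{Asymptotics for linear statistics}\label{sec:lin}

\subsection{The variance for smooth test functions}

\begin{prop}\label{prop:disc}
If $\phi$ is of disc type and $u$ is smooth and real, then $Q_k(u)\to\sigma^2(u)$.
\end{prop}

\begin{proof}
Let $\tau$ be a weak limit of the measures $\tau_k$ in \eqref{eq:cov}. By Proposition \ref{prop:mass}, it is carried by $B\cup\Sigma$. By Corollary \ref{cor:cov},
\[
\int h\,d\tau=\int h\,dd^cu\wedge T\qquad\text{for all }h\in\cR .
\]
Define a signed measure $\hat\tau$ on $D$ by $\int v\,d\hat\tau=\int\tilde v\,dd^cu\wedge T$. It is also carried by $B\cup\Sigma$. The difference $\tau-\hat\tau$ annihilates every $h\in\cR$ which is harmonic along all leaves.

In particular it annihilates $C_c^\infty(B)$, so it is carried by $\Sigma$. In a tube, it annihilates the real parts of the functions $\chi(\alpha)\xi(|\zeta|)\zeta^j$, where $j\ge0$, $\chi\in C_c^\infty(W,\C)$ and $\xi$ is a cutoff as above. Indeed, these functions are admissible by Lemma \ref{lem:tube}. Their real parts span a dense subspace of $C_0(\partial\Delta\times W)$. Hence $\tau=\hat\tau$.

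Thus $Q_k(u)\to-\int\tilde u\,dd^cu\wedge T$, which equals $\sigma^2(u)$ by Lemma \ref{lem:formula}.
\end{proof}

\begin{prop}\label{prop:dense}
Let $\phi$ be any $C^{1,1}$ weight. If $u\in C^2(X)$ is a uniform limit on $D$ of elements of $\cR$, then $Q_k(u)\to\sigma^2(u)$.
\end{prop}

\begin{proof}
Let $v\in C^2(X)$ be real with $v=u$ on $D$. By \eqref{eq:cov}, $Q_k(u)-Q_k(v)=Q_k(u-v,u+v)\to0$. Choose $h\in\cR$ with $|v-h|\le\eps$ on $D$. By \eqref{eq:cov} and Corollary \ref{cor:cov},
\[
\limsup_k|Q_k(v)-\cE(h,v)|\le C_v\,\eps .
\]
Put $w=\operatorname{sgn}(v-h)\,(|v-h|-\eps)_+$. This Lipschitz function vanishes on $D$, and $|v-w-h|\le\eps$ on $X$. Since $dd^cv\wedge T$ is a finite measure,
\[
|\cE(h,v)-\cE(v-w,v)|\le C_v\,\eps .
\]
At almost every point, one of $d(v-w-h)$ and $dw$ vanishes. With \eqref{eq:orth} this gives $\cE(v-w,w)=0$. Consequently
\[
\cE(v-w,v)=\cE(v-w)=\cE(v)-\cE(w),
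\]
and this number lies between $\sigma^2(u)$ and $\cE(v)$. Letting $\eps\to0$, we obtain
\[
\sigma^2(u)\le\liminf Q_k(u)\le\limsup Q_k(u)\le\cE(v).
\]
A Lipschitz function vanishing on $D$ is an $H^1$ limit of functions in $C^\infty_c(X\setminus D)$. Hence the infimum of $\cE(v)$ over the functions $v$ considered is $\sigma^2(u)$.
\end{proof}

\subsection{The variance for Lipschitz test functions}

Smooth functions are not dense in the Lipschitz norm, so Theorem \ref{thm:moment} alone does not allow an approximation argument. We first show that distances between $k^{-1/2}$ and a small constant contribute little to the variance.

\begin{prop}\label{prop:lip}
Suppose that $T=0$ almost everywhere on $D\setminus S$, and that $Q_k(u)\to\sigma^2(u)$ for all smooth real $u$. Then the same holds for all real Lipschitz $u$.
\end{prop}

\begin{proof}
Embed $X$ smoothly in $\R^p$, with coordinates $x_1,\dots,x_p$, and let $d(x,y)$ be the Euclidean distance. For real Lipschitz $u$ put
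\[
I_R(u)=\lim_{k\to\infty}\iint_{d\le R/\sqrt k}|u(x)-u(y)|^2d\nu_k .
\]
This limit exists, and $I_R(u)$ increases to $\cE_S(u)$ as $R\to\infty$, by the argument of \cite[Section 5.4]{Be18}. Namely, the density in $x$ of the integral is at most $CR^2k^{-n}\rho_k(x)$, which is bounded and tends to $0$ in $L^1(X\setminus S)$. At almost every $x\in S$ we may write $u=u(x)+2\re(\xi\cdot z)+o(|z|)$. By \eqref{eq:scale}, the density then converges to the integral of
\[
\tfrac12c^{-1}\pi^{-2n}\,|2\re(\xi\cdot z)|^2e^{-|z|^2}
\]
over an ellipsoid, and these ellipsoids exhaust $\C^n$ as $R\to\infty$. The integral over $\C^n$ is $|\xi|^2/(c\pi^n)$, the density of $\Gamma(u)$.

Now define
\[
J(R,r)=\limsup_k\iint_{R/\sqrt k<d\le r}d^2\,d\nu_k .
\]
We claim that $\inf_{R,r}J(R,r)=0$. For $t>0$, let $v$ range over the $2p$ functions $t^{-1}\cos tx_j$ and $t^{-1}\sin tx_j$. Then $\sum_v\Gamma(v)=\sum_j\Gamma(x_j)$, and $\sum_v|v(x)-v(y)|^2\ge d(x,y)^2/2$ when $d(x,y)\le1/t$. Since $Q_k(v)\to\sigma^2(v)$, it follows that
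\[
\tfrac12\inf_RJ(R,1/t)\le\sum_v\sigma^2(v)-\sum_j\cE_S(x_j).
\]
If $\chi$ is smooth and equal to $1$ on $D$, then
\[
\sum_v\sigma^2(v)\le\sum_v\cE(\chi v)=\sum_j\int\chi^2\,\Gamma(x_j)+p\,t^{-2}\cE(\chi).
\]
Let $t\to\infty$, and then let $\chi$ decrease to $1_D$. The right side tends to $\sum_j\int_D\Gamma(x_j)=\sum_j\cE_S(x_j)$. This proves the claim.

Given a real Lipschitz $u$, choose smooth $u_j\to u$ uniformly and in $H^1$, with bounded Lipschitz constants. By Theorem \ref{thm:moment}, $\nu_k(\{d>r\})\le Cr^{-2}$. Splitting the integral \eqref{eq:var} into three regions gives
\[
\limsup_kQ_k(u-u_j)\le\cE_S(u-u_j)+CJ(R,r)+Cr^{-2}\sup|u-u_j|^2 .
\]
By the claim, the left side tends to $0$ as $j\to\infty$. Also $\sigma(u-u_j)\to0$. Since $Q_k^{1/2}$ and $\sigma$ are seminorms, the proposition follows.
\end{proof}

\subsection{The central limit theorem (proofs of Theorems \ref{thm:main} and \ref{thm:rough})}

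In each case of the two theorems we now know that $Q_k(u)\to\sigma^2(u)$:
\begin{itemize}
\item for Theorem \ref{thm:main}, by Propositions \ref{prop:disc} and \ref{prop:lip};
\item for Theorem \ref{thm:rough}(1), by Corollary \ref{cor:cov} and \eqref{eq:orth};
\item for Theorem \ref{thm:rough}(2), by Proposition \ref{prop:dense};
\item for Theorem \ref{thm:rough}(3), by Propositions \ref{prop:dense} and \ref{prop:lip}.
\end{itemize}
Neither the hypotheses nor $\sigma^2(u)$ depend on $\mu$, so this convergence holds for every continuous positive volume form. Formula \eqref{eq:formula} was proved in Lemma \ref{lem:formula}.

For real $t$ let $f_k(t)=\log\EE\exp(tk^{-(n-1)/2}\widetilde\cN_k[u])$. Then $f_k(0)=f_k'(0)=0$. By \eqref{eq:tilt}, $f_k''(t)$ is the quantity $Q_k(u)$ computed for the measure $e^{w_k}\mu$, where $w_k=tk^{-(n-1)/2}u$. It is bounded uniformly in $k$ and $t$ by Theorem \ref{thm:moment}.

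If $n=1$, then $w_k$ does not depend on $k$, so $f_k''(t)\to\sigma^2(u)$. If $n\ge2$, then $w_k\to0$ uniformly. By \eqref{eq:var}, $k^{n-1}Q_k(u)$ is the squared Hilbert--Schmidt norm of multiplication by $u$, viewed as a map
\[
H^0(X,kL)\longrightarrow L^2(X,kL)/H^0(X,kL).
\]
Replacing $\mu$ by $e^{w_k}\mu$ changes the squared norms on both spaces by factors between $e^{\inf w_k}$ and $e^{\sup w_k}$. Hence $f_k''(t)=(1+o(1))Q_k(u)\to\sigma^2(u)$ in this case too.

By dominated convergence, $f_k(t)\to t^2\sigma^2(u)/2$ for real $t$. The entire functions on the left side of \eqref{eq:clt} are locally uniformly bounded by Theorem \ref{thm:moment}. Vitali's theorem extends the convergence to $t\in\C$. \qed

\section{Outlook on leaves of other topological types}\label{sec:outlook}

The conclusion of Theorem \ref{thm:main} does not hold for all smooth weights. For planar droplets with an annular gap, Ameur, Charlier and Cronvall \cite{ACC} show that the fluctuations contain a discrete Gaussian part which oscillates with $k$, so that the variance need not converge. Take the product of such an example with a positively curved line bundle $(Y,L_Y)$, and a test function depending only on the first factor. By \eqref{eq:var}, the variance is multiplied by $\dim H^0(Y,kL_Y)$. So the scaled variance can fail to converge in every dimension, even when the complement of the droplet is smoothly foliated. The offending leaves are annuli.

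In our proof, simple connectivity enters through the frame $\varepsilon$ of Lemma \ref{lem:tube} and through the density of real parts of holomorphic functions on the boundary of a leaf. For $n\ge2$ and multiply connected leaves, the oscillations coming from different leaves might cancel when their periods vary. It would be interesting to know whether \eqref{eq:clt} holds under such a non-resonance condition. We also leave open the extension of Theorems \ref{thm:main} and \ref{thm:rough} to line bundles which are big but not ample.

\end{document}
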